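\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,stmaryrd,enumerate}

\newcommand{\h}{\mathtt{h}}
\newcommand{\hmap}{\h^{\mathrm{MAP}}}
\newcommand{\vn}{\varoast}
\newcommand{\cn}{\boxast}
\newcommand{\Dz}{\Delta_0}
\newcommand{\Di}{\Delta_\infty}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Bh}{\mathfrak{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\extR}{\overline{\mathbb{R}}}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mb}{\mathsf{b}}
\newcommand{\mc}{\mathsf{c}}
\newcommand{\mr}{\mathsf{r}}
\newcommand{\mmu}{\mathsf{u}}
\newcommand{\mv}{\mathsf{v}}
\newcommand{\mx}{\mathsf{x}}
\newcommand{\my}{\mathsf{y}}
\newcommand{\mz}{\mathsf{z}}
\newcommand{\mT}{\mathsf{T}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
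\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A Proof of Exponentially Fast Threshold Saturation for Spatially-Coupled LDPC Codes on BMS Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spatial coupling raises the belief-propagation (BP) threshold of an irregular low-density parity-check (LDPC) ensemble toward its potential threshold on binary memoryless symmetric (BMS) channels. The known proofs need a coupling width $w$ inversely proportional to the energy gap, although the threshold has long been expected to converge exponentially in $w$.

In this paper, a width logarithmic in the inverse energy gap is shown to suffice. For every ensemble with degrees between $2$ and $d$, and every ordered family of BMS channels, the coupled BP threshold lies within $15d^3\,2^{-w/(90d)}$ of the MAP threshold of the underlying ensemble. The identification with the MAP threshold comes from a proof of the replica-symmetric entropy formula for all these ensembles. The bound also holds for degree distributions with exponential tails on the scale $d$, and over that class the exponent $w/d$ is optimal. As a consequence, width $O(\log^2(1/\delta))$ suffices to come within $\delta$ of capacity universally.
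\end{abstract}

\section{Introduction}

Spatially-coupled (SC) LDPC codes originate in the convolutional construction of \cite{FZ99}, whose thresholds were computed in \cite{LSCZ10}. Kudekar, Richardson, and Urbanke explained their performance by \emph{threshold saturation}: as the coupling width $w$ grows, the BP threshold of a coupled regular ensemble on the binary erasure channel (BEC) tends to the MAP threshold of the underlying ensemble \cite{KRU11}. For regular ensembles on BMS channels, they proved saturation to the area threshold with an error $O(w^{-1/2})$ \cite{KRU13}.

Potential functions extend these results to irregular ensembles. This was done for the BEC in \cite{YJNP12}, and for BMS channels by Kumar, Young, Macris, and Pfister \cite{KYMP12,KYMP14}. Their theorem states that density evolution (DE) succeeds below the potential threshold $\h^*$ whenever $w>K_{\lambda,\rho}/(2\Delta E)$, where $\Delta E$ is the energy gap and $K_{\lambda,\rho}$ depends on the degree distributions. The method has recently been carried to nonbinary and MacKay--Neal ensembles \cite{LH26,Kasai26}; see \cite{Qiu26} for a survey.

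Two questions are left open by this theorem. The first is the speed of saturation. The bound above gives a gap of order $1/w$ at best, while the computations in \cite{KRU11} show a far smaller gap, and exponential decay is expected from the study of related models \cite{HMU12,HMU13}. The second is whether $\h^*$ equals the MAP threshold $\hmap$. The inequality $\hmap\le\h^*$ is obtained in \cite{KYMP14} from \cite{Mon05,KM09}, for even check degrees or special channels and under a stability hypothesis. Giurgiu, Macris, and Urbanke \cite{GMU16} proved the Maxwell construction for a class of ensembles with a fixed even check degree. The erasure case in general follows from the rank formula of \cite{CEGHR20}.

This paper answers both questions. Throughout, the edge-perspective degree distributions $\lambda,\rho$ are polynomials with $\lambda(0)=\rho(0)=0$, so all degrees are at least two. We call $d\ge1$ a \emph{degree scale} of $(\lambda,\rho)$ if
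\begin{equation}\label{eq:scale}
\lambda(1+1/d)\le3,\qquad \rho(1+1/d)\le3 .
\end{equation}
The maximum node degree is always a degree scale. Let $\h_w$ be the supremum of the channel entropies at which coupled DE of width $w$ converges to perfect decoding for every chain length. The main result is as follows.

\begin{theorem}\label{thm:main}
\begin{enumerate}[a)]
\item Let $(\lambda,\rho)$ have degree scale $d$, and let $\mc(\h)$ be a family of BMS channels, ordered by degradation and parameterized by entropy. Then $\hmap=\h^*$ and, for every $w\ge1$,
\[
0\le\hmap-\h_w\le15\,d^3\,2^{-w/(90d)} .
\]
\item There is an absolute constant $C$ such that, for all $d\ge C$ and $w\ge d$, some pair $(\lambda,\rho)$ with degree scale $d$ satisfies $\hmap-\h_w\ge e^{-Cw/d}$ on the BEC.
\end{enumerate}
\end{theorem}

Thus, for large $d$ and $w\gg d\log d$, the worst-case gap at degree scale $d$ is $e^{-\Theta(w/d)}$. The pair in part b) depends on $w$, and its maximum degree grows linearly with $w$. We do not prove a lower bound for a fixed pair such as the $(3,6)$ ensemble.

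The potential functional, and the idea of comparing a fixed point with its shift, are taken from \cite{YJNP12,KYMP12}. There, the two are joined by a straight line. Here, they are joined by a polynomial curve of degree proportional to $w/d$, along which the fixed-point equations hold up to an exponentially small error. The exact identity that this approximates appears for scalar continuum systems in \cite{KRU15}. Exponentially small discretization effects are familiar in analytic dynamics \cite{Nei84} and for lattice waves \cite{JW16}, and interpolation of orbits is used for averaging in \cite{GV18}. The proof of $\hmap=\h^*$ adapts the scheme of Coja-Oghlan et al.\ \cite{CKPZ18,CHLMPP20}. The theorem of \cite{CHLMPP20} treats prescribed degrees, but it assumes positive, balanced factors, which excludes parity checks and channel observations of single bits.

\section{Preliminaries}

The standard facts in this section can be found in \cite[Sec.~4.1]{RU08} and \cite[Sec.~II]{KYMP14}.

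\subsection{Measure Algebras}

A finite signed measure $\ma$ on $\extR$ is \emph{symmetric} if $\ma(-E)=\int_Ee^{-\alpha}\ma(d\alpha)$ for all Borel sets $E$. Its \emph{mass} is $\ma(\extR)$, and $\|\ma\|$ is its total variation norm. The set $\cX$ of symmetric probability measures is the set of log-likelihood ratio distributions of BMS channels.

The variable-node operator $\vn$ is convolution under addition of $\alpha$. The check-node operator $\cn$ is convolution under multiplication of $\tanh(\alpha/2)$. Each operator $*\in\{\vn,\cn\}$ is bilinear, commutative and associative, preserves $\cX$, and satisfies
\begin{equation}\label{eq:norm}
\|\ma*\mb\|\le\|\ma\|\,\|\mb\| .
\end{equation}
This inequality also holds for complex measures. The identities of $\vn$ and $\cn$ are $\Dz$ and $\Di$, respectively, and $\Di\vn\ma=\ma(\extR)\Di$. For a polynomial $p(\alpha)=\sum p_j\alpha^j$, we write $p^*(\ma)=\sum p_j\ma^{*j}$.

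\subsection{Degradation and Functionals}

We write $\ma'\succeq\ma$ if the channel $\ma'$ is degraded with respect to $\ma$. This partial order on $\cX$ has least element $\Di$ and greatest element $\Dz$. It is preserved by $\vn$, $\cn$, and mixtures.

The entropy, Bhattacharyya, and moment functionals are
\[
\Ent(\ma)=\int\log_2(1+e^{-\alpha})\,\ma(d\alpha),\qquad
\Bh(\ma)=\int e^{-\alpha/2}\,\ma(d\alpha),\qquad
M_k(\ma)=\int\tanh^{2k}(\tfrac\alpha2)\,\ma(d\alpha).
\]
On $\cX$ they take values in $[0,1]$. Degradation increases $\Ent$ and $\Bh$ and decreases each $M_k$. With $\gamma_k=1/(2k(2k-1)\ln2)$, so that $\sum_{k\ge1}\gamma_k=1$, one has
\begin{equation}\label{eq:series}
\Ent(\ma)=\ma(\extR)-\sum_{k\ge1}\gamma_kM_k(\ma),\qquad M_k(\ma\cn\mb)=M_k(\ma)M_k(\mb).
\end{equation}
For $\ma,\mb\in\cX$, one also has $\Bh(\ma\vn\mb)=\Bh(\ma)\Bh(\mb)$, $\Bh(\ma\cn\mb)\le\Bh(\ma)+\Bh(\mb)$, and
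\begin{equation}\label{eq:compare}
1-M_1(\ma)\le\Ent(\ma)\le\Bh(\ma)\le\sqrt{1-M_1(\ma)} .
\end{equation}

Define
\[
\ip\ma\mb=\sum_k\gamma_kM_k(\ma)M_k(\mb),\qquad|\ma|_\Ent=\sum_k\gamma_k|M_k(\ma)| .
\]
Then $|\ip\ma\mb|\le\sup_k|M_k(\ma)|\,|\mb|_\Ent\le\|\ma\|\,|\mb|_\Ent$. Under the metric $|\ma-\mb|_\Ent$, the space $\cX$ is compact, the operators and functionals above are continuous, the order is closed, and monotone sequences converge.

The duality rule $\Ent(\ma\vn\mb)+\Ent(\ma\cn\mb)=\Ent(\ma)+\Ent(\mb)$ on $\cX$ extends bilinearly. Together with \eqref{eq:series}, it shows that, whenever $\my$ has mass zero,
\begin{equation}\label{eq:dual}
\Ent(\ma\cn\my)=-\ip\ma\my,\qquad\Ent(\ma\vn\my)=\ip{\ma-\ma(\extR)\Di}\my .
\end{equation}

\begin{proposition}\label{prop:slope}
Let $\ma,\ma',\mz\in\cX$ with $\ma'\succeq\ma$, and put $\eta=\Ent(\ma'-\ma)$. Then
\[
|\ma'-\ma|_\Ent=\eta,\qquad\Bh(\mz)^2\eta\le\Ent((\ma'-\ma)\vn\mz)\le\eta,\qquad\Bh(\ma')-\Bh(\ma)\ge\eta/2 .
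\]
\end{proposition}
\begin{IEEEproof}
The numbers $e_k=M_k(\ma-\ma')$ are nonnegative and $\sum\gamma_ke_k=\eta$, which is the first claim. By \eqref{eq:dual}, the middle quantity equals $\sum\gamma_k(1-M_k(\mz))e_k$, and $1-M_k(\mz)\ge1-M_1(\mz)\ge\Bh(\mz)^2$. Finally, $\Bh(\ma)=\int(1-\tanh^2(\alpha/2))^{1/2}\ma(d\alpha)$ by symmetry. Expanding the square root gives
\[
\Bh(\ma')-\Bh(\ma)=\sum_k\binom{2k}k\frac{e_k}{(2k-1)4^k}\ge\eta\ln2,
\]
because $\binom{2k}k\ge4^k/(2k)$.
\end{IEEEproof}

\section{Single System}

Let $L,R$ be the node-perspective degree distributions, so that $\lambda=L'/L'(1)$ and $\rho=R'/R'(1)$. The ensemble LDPC$(\lambda,\rho)$ is formed by a uniform matching of variable and check sockets. By \eqref{eq:scale} and convexity,
\begin{equation}\label{eq:derivs}
\lambda'(1)\le2d,\qquad\rho'(1)\le2d,\qquad2\le L'(1)\le1+\lambda'(1)\le3d .
\end{equation}
For a channel $\mc\in\cX$, the DE update is $\mT_\mc(\mx)=\mc\vn\lambda^\vn(\rho^\cn(\mx))$. It is monotone in both $\mx$ and $\mc$.

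\begin{definition}[\cite{KYMP12,KYMP14}]
The \emph{potential functional} is
\begin{align*}
U(\mx;\mc)&=L'(1)\Phi(\mx)-\Ent\big(\mc\vn L^\vn(\rho^\cn(\mx))\big),\\
\Phi(\mx)&=\frac{\Ent(R^\cn(\mx))}{R'(1)}+\Ent(\rho^\cn(\mx))-\Ent(\mx\cn\rho^\cn(\mx)).
\end{align*}
The \emph{basin of attraction} $\cV(\mc)$ is the set of $\mx$ with $\mT_\mc^\ell(\mx)\to\Di$ as $\ell\to\infty$. The \emph{energy gap} is $\Delta E(\mc)=\inf_{\mx\in\cX\setminus\cV(\mc)}U(\mx;\mc)$, with $\inf\emptyset=\infty$.
\end{definition}

The basin is defined as in the journal version \cite{KYMP14}. Note that $U(\Di;\mc)=0$, and that degrading $\mc$ does not increase $U$. By \eqref{eq:series},
\begin{equation}\label{eq:phi}
\Phi(\mx)=\sum_k\gamma_k\varphi(M_k(\mx)),\qquad
\varphi(m)=\frac{1-R(m)}{R'(1)}-(1-m)\rho(m)=\int_m^1(1-s)\rho'(s)\,ds .
\end{equation}
From \eqref{eq:dual} and \eqref{eq:phi}, the derivative of $U$ in a direction $\my$ of mass zero is
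\begin{equation}\label{eq:dU}
\mathrm dU(\mx;\mc)[\my]=L'(1)\,\ip{\mx-\mT_\mc(\mx)}{\rho'^\cn(\mx)\cn\my}.
\end{equation}

\begin{definition}
A \emph{family} is a map $\mc:[0,1]\to\cX$ that is increasing in the degradation order and has $\Ent(\mc(\h))=\h$. Its \emph{potential threshold} and \emph{MAP threshold} are
\[
\h^*=\sup\{\h:\Delta E(\mc(\h))>0\},\qquad
\hmap=\sup\Big\{\h:\liminf_{n\to\infty}\tfrac1n\E\,H(X^n\mid Y^n(\mc(\h)))=0\Big\},
\]
where $X^n$ is a uniform codeword and the expectation is over LDPC$(\lambda,\rho)$.
\end{definition}

\begin{lemma}\label{lem:single}
Let $\mc\in\cX$.
\begin{enumerate}[a)]
\item Every minimizer $\mx$ of $U(\cdot;\mc)$ on $\cX$ satisfies $\mT_\mc(\mx)\preceq\mx$.
\item If $\mT_\mc(\mx)\preceq\mx$, then $U(\mT_\mc(\mx);\mc)\le U(\mx;\mc)$.
\item If $\Bh(\mc)\lambda'(0)\rho'(1)>1$, then $\min_\cX U(\cdot;\mc)<0$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
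Parts a) and b) follow \cite{KYMP14}. Put $\my=\mT_\mc(\mx)-\mx$. The derivative \eqref{eq:dU} equals $-L'(1)\sum\gamma_k\rho'(M_k(\mx))M_k(\my)^2$, and it must be nonnegative at a minimizer. If $\mx\ne\Dz$, then every $M_k(\mx)$ is positive, so $\my=0$. If $\mx=\Dz$, then a) is trivial. For b), the points $\mx_t=\mx+t\my$, $0\le t\le1$, satisfy $\mx_t\succeq\mT_\mc(\mx)\succeq\mT_\mc(\mx_t)$. Hence $M_k(\mx_t-\mT_\mc(\mx_t))\le0\le M_k(\my)$, and \eqref{eq:dU} is nonpositive along the segment.

For c), let $\mz_m\in\cX$ be Gaussian with mean $m$ and variance $2m$, so that $\mz_m\vn\mz_m=\mz_{2m}$. Put $\my=\mz_m-\Di$ and $\mx_t=\Di+t\my$. Then $\mT_\mc(\mx_t)=\Di+t\lambda'(0)\rho'(1)\,\mc\vn\my+O(t^2)$ in norm. By \eqref{eq:dU} and \eqref{eq:dual},
\[
\frac d{dt}U(\mx_t;\mc)=tL'(1)\rho'(1)\big[\Ent(\mz_{2m})-\lambda'(0)\rho'(1)\Ent(\mc\vn\mz_{2m})\big]+O(t^2).
\]
The Gaussian density gives
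\[
\sqrt{4\pi m}\,e^{m/4}\,\Ent(\mc\vn\mz_m)=\int_{\mathbb R}e^{-\beta/2}\int_{\mathbb R}e^{\alpha/2}\log_2(1+e^{-\alpha})\,e^{-(\alpha-\beta)^2/(4m)}\,d\alpha\,\mc(d\beta).
\]
As $m\to\infty$, this increases to $\Bh(\mc)$ times a finite positive constant. Comparing with the case $\mc=\Dz$ shows that $\Ent(\mc\vn\mz_m)/\Ent(\mz_m)\to\Bh(\mc)$. So the bracket above is negative for large $m$, and then $U(\mx_t;\mc)<0$ for small $t>0$.
\end{IEEEproof}

\begin{lemma}\label{lem:gap}
For every family, $\min_\cX U(\cdot;\mc(\h))<0$ if and only if $\h>\h^*$. For $\h<\h^*$,
\[
\Delta E(\mc(\h))\ge2^{-14}d^{-10}(\h^*-\h)^5 .
\]
\end{lemma}
\begin{IEEEproof}
By Proposition~\ref{prop:slope}, $\min U(\cdot;\mc(\h))$ is continuous and nonincreasing in $\h$. It therefore vanishes exactly on an interval $[0,\h^\circ]$. If $\h>\h^\circ$, then by Lemma~\ref{lem:single}a,b the DE iterates of a minimizer have potential bounded by the negative minimum. They cannot tend to $\Di$, so $\Delta E(\mc(\h))<0$. It remains to prove the stated bound with $\h^\circ$ in place of $\h^*$, since this also gives $\h^\circ=\h^*$.

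Let $\eta=\h^\circ-\h>0$, $\mc=\mc(\h)$, and $\mc^\circ=\mc(\h^\circ)$. Take $\mx\notin\cV(\mc)$ and put $b=\Bh(\rho^\cn(\mx))$. After one DE step, this quantity is at most $\rho'(1)\Bh(\mc)\lambda(b)$. Since $\lambda$ is convex and the iterates do not tend to $\Di$, we must have
\[
b>0,\qquad\rho'(1)\Bh(\mc)\lambda(b)\ge b .
\]
Lemma~\ref{lem:single}c, applied to $\mc^\circ$, and Proposition~\ref{prop:slope} give
\[
\Bh(\mc)\lambda'(0)\rho'(1)\le\Bh(\mc)/\Bh(\mc^\circ)\le1-\eta/2 .
\]
Using $\lambda(b)\le\lambda'(0)b+b^2$ and \eqref{eq:derivs}, we get $1\le1-\eta/2+2db$. Thus $b\ge\eta/(4d)$ and $\lambda(b)\ge b/(2d)\ge\eta/(8d^2)$. It follows that
\[
L(b)=L'(1)\int_0^b\lambda\ \ge\ \frac2{\lambda'(1)}\int_0^b\lambda\lambda'\ \ge\ \frac{\lambda(b)^2}{2d}\ \ge\ \frac{\eta^2}{2^7d^5}.
\]
Finally, Proposition~\ref{prop:slope} with $\mz=L^\vn(\rho^\cn(\mx))$ gives $U(\mx;\mc)\ge U(\mx;\mc^\circ)+\eta L(b)^2\ge\eta L(b)^2$.
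\end{IEEEproof}

\begin{remark}
The first statement of Lemma~\ref{lem:gap} was proved in \cite{KYMP14} when $\h^*$ is below the stability threshold, and was conjectured in general \cite[Remark~31]{KYMP14}. For the relation between stability and MAP error probabilities, see \cite{LU20}.
\end{remark}

\begin{theorem}\label{thm:rs}
For every pair $(\lambda,\rho)$ and every BMS channel $\mc$,
\[
\lim_{n\to\infty}\tfrac1n\E\,H(X^n\mid Y^n(\mc))=-\min_{\mx\in\cX}U(\mx;\mc).
\]
Consequently, by Lemma~\ref{lem:gap}, $\hmap=\h^*$ for every family.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:rs}.
\end{IEEEproof}

\section{Coupled System}

\subsection{Spatial Coupling}

In the $(\lambda,\rho,N,w)$ ensemble of \cite{KYMP12}, variable nodes occupy positions $1,\dots,2N$. The edges leaving position $i$ are spread evenly over the check positions $i,\dots,i+w-1$, and unused check sockets carry known bits. Only the DE of this ensemble is needed.

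Underlined symbols denote sequences indexed by $\Z$. Orders and operators act on them entrywise. Define
\[
(A\ul\ma)_i=\frac1w\sum_{j=0}^{w-1}\ma_{i+j},\qquad(A^\top\ul\ma)_i=\frac1w\sum_{j=0}^{w-1}\ma_{i-j}.
\]
For a channel profile $\ul\mc\in\cX^\Z$ and variable-node outputs $\ul\mv\in\cX^\Z$, one DE step is
\begin{equation}\label{eq:de}
\ul\mx=A^\top\ul\mv,\qquad\ul\mmu=\rho^\cn(\ul\mx),\qquad\ul\my=A\ul\mmu,\qquad\mT(\ul\mv)=\ul\mc\vn\lambda^\vn(\ul\my).
\end{equation}
The iterates of the constant sequence $\Dz$ decrease to the \emph{maximal fixed point}. It dominates every $\ul\mv$ with $\ul\mv\preceq\mT(\ul\mv)$, and it is monotone in $\ul\mc$. In particular, it is nondecreasing in $i$ whenever $\ul\mc$ is.

The \emph{chain} of length $2N$ has $\mc_i=\mc$ for $1\le i\le2N$ and $\mc_i=\Di$ elsewhere. It \emph{decodes} if its only fixed point is the constant sequence $\Di$. Thus $\h_w$ is the supremum of those $\h$ for which every chain with channel $\mc(\h)$ decodes.

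\subsection{Spatially-Coupled Potential}

It is convenient to treat the outputs of the two node types as independent variables.

\begin{definition}
Let $\ul\mv,\ul\mmu$ be sequences of signed symmetric measures of mass one, and put $\ul\mx=A^\top\ul\mv$ and $\ul\my=A\ul\mmu$. The \emph{local potential} at position $i$ is
\[
W_i=L'(1)\Big[\frac{\Ent(R^\cn(\mx_i))}{R'(1)}+\ip{\mv_i-\Di}{\my_i}\Big]-\Ent(\mc_i\vn L^\vn(\my_i)).
\]
\end{definition}

If $\mv_i=\mx_i=\ma$ and $\my_i=\rho^\cn(\ma)$, then \eqref{eq:series} shows that $W_i=U(\ma;\mc_i)$.

\begin{lemma}\label{lem:dW}
Let the entries of $\ul\mv,\ul\mmu$ be polynomials in $t\in[0,1]$, of mass one and uniformly bounded norm. Denote $t$-derivatives by dots, and suppose that $\sum_i(|\dot\mv_i|_\Ent+|\dot\mmu_i|_\Ent)$ is bounded in $t$. Then $\sum_i|\dot W_i|$ is bounded in $t$, and
\[
\sum_i\dot W_i=L'(1)\sum_i\Big[\ip{\mmu_i-\rho^\cn(\mx_i)}{\dot\mx_i}+\ip{\mv_i-\mc_i\vn\lambda^\vn(\my_i)}{\dot\my_i}\Big].
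\]
\end{lemma}
\begin{IEEEproof}
By \eqref{eq:dual},
\[
\dot W_i/L'(1)=-\ip{\rho^\cn(\mx_i)}{\dot\mx_i}+\ip{\dot\mv_i}{\my_i}+\ip{\mv_i-\mc_i\vn\lambda^\vn(\my_i)}{\dot\my_i}.
\]
Each term is absolutely summable, uniformly in $t$. Moreover, $\sum_i\ip{\dot\mv_i}{(A\ul\mmu)_i}=\sum_i\ip{\dot\mx_i}{\mmu_i}$.
\end{IEEEproof}

The next lemma is the converse of \cite{KYMP14}. By Lemma~\ref{lem:gap}, it no longer needs a stability hypothesis.

\begin{lemma}\label{lem:converse}
If $\h>\h^*$, then for every $w$ all sufficiently long chains with channel $\mc=\mc(\h)$ fail to decode.
\end{lemma}
\begin{IEEEproof}
Let $\ma$ minimize $U(\cdot;\mc)$. Then $U(\ma;\mc)<0$ and $\mT_\mc(\ma)\preceq\ma$. For $\ul\mv$ equal to $\Di$ outside $[1,2N]$, let $W(\ul\mv)$ be the finite sum $\sum_iW_i$, evaluated at $\ul\mmu=\rho^\cn(A^\top\ul\mv)$. Start DE from the sequence equal to $\ma$ on $[1,2N]$. Its potential is $2NU(\ma;\mc)+O(w)$, which is negative for large $N$, and its iterates decrease.

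On the segment $\ul\mv(t)$ from one iterate to the next, $\ul\mv(t)\succeq\mT(\ul\mv(t))$ and $M_k(\dot\my_i)\ge0$. Lemma~\ref{lem:dW} then shows that $W$ does not increase. The limit is a fixed point with $W<0$, so it is not identically $\Di$.
\end{IEEEproof}

\section{A Proof of Exponential Threshold Saturation}

Call a fixed point of \eqref{eq:de} a \emph{front} for $\mc$ if it is nondecreasing in $i$ and the channel profile is constantly $\mc$. Its limits $\mv_\pm=\lim_{i\to\pm\infty}\mv_i$ are fixed points of $\mT_\mc$.

The proof has three steps. Lemma~\ref{lem:front} extracts a front from any chain that fails to decode, which removes the boundary from the problem. Lemma~\ref{lem:smooth} bounds the finite differences of all orders of a front. Lemma~\ref{lem:balance} uses these bounds to show that the two ends of a front have almost equal potential. The energy gap must then be exponentially small.

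\begin{lemma}\label{lem:front}
Suppose that $\Delta E(\mc)>0$ and that some chain with channel $\mc$ fails to decode. Then there are a channel $\mc'\preceq\mc$ and a front for $\mc'$ with $\mv_-=\Di$ and $\mv_+\notin\cV(\mc)$.
\end{lemma}
\begin{IEEEproof}
Since $U$ is continuous and $U(\Di;\mc)=0$, there is $\delta>0$ such that $\Ent(\ma)\le\delta$ implies $\ma\in\cV(\mc)$. If $\ma\ne\Di$ is a fixed point of $\mT_{\mc'}$ for some $\mc'\preceq\mc$, then its iterates under $\mT_\mc$ increase. Hence, for every such $\ma$,
\begin{equation}\label{eq:far}
\ma\notin\cV(\mc)\quad\text{and}\quad\Ent(\ma)>\delta .
\end{equation}

For $m\ge1$, consider the slowly varying profile
\[
\mc^m_i=\theta^m_i\mc+(1-\theta^m_i)\Di,\qquad\theta^m_i=\min\{1,\max\{0,i/m\}\}.
\]
Its maximal fixed point $\ul\mv^m$ is nondecreasing and equals $\Di$ for $i\le0$. It dominates the translate by $m$ of a nontrivial fixed point of the chain. So its limit at $+\infty$ is a nontrivial fixed point of $\mT_\mc$. By \eqref{eq:far}, there is a first index $i_m$ with $\Ent(\mv^m_{i_m})>\delta$.

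By compactness, along a subsequence, $\theta^m_{i_m}\to\theta$ and $\mv^m_{i_m+i}\to\mv_i$ for every $i$. Then $\theta^m_{i_m+i}\to\theta$ for every $i$ as well. So $\ul\mv$ is a front for $\mc'=\theta\mc+(1-\theta)\Di$, and $\Ent(\mv_-)\le\delta\le\Ent(\mv_+)$. The conclusion follows from \eqref{eq:far}.
\end{IEEEproof}

Let $(\nabla\ul\ma)_i=\ma_{i+1}-\ma_i$ and $\|\ul\ma\|=\sup_i\|\ma_i\|$. Put
\[
s=\frac w{6d},\qquad\|\ul\ma\|_n=\sum_{k=0}^n\frac{s^k}{k!}\|\nabla^k\ul\ma\| .
\]

\begin{lemma}\label{lem:smooth}
Let $\ul\mv$ be a front, with $\ul\mx,\ul\mmu,\ul\my$ as in \eqref{eq:de}. For every $n\ge0$,
\[
\|\ul\mx\|_n,\ \|\ul\my\|_n\le1+1/d,\qquad\|\ul\mmu\|_n,\ \|\ul\mv\|_n\le3 .
\]
\end{lemma}
\begin{IEEEproof}
The Leibniz rule
\[
(\nabla^k(\ul\ma*\ul\mb))_i=\sum_{j=0}^k\binom kj(\nabla^j\ul\ma)_i*(\nabla^{k-j}\ul\mb)_{i+j}
\]
and \eqref{eq:norm} show that $\|\cdot\|_n$ is submultiplicative for both operators. A constant sequence in $\cX$ has norm one. Hence $\|\ul\mmu\|_n\le\rho(\|\ul\mx\|_n)$ and $\|\ul\mv\|_n\le\lambda(\|\ul\my\|_n)$. By \eqref{eq:scale}, the first pair of bounds implies the second for the same $n$.

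Next, $(\nabla A\ul\mmu)_i=(\mmu_{i+w}-\mmu_i)/w$, so $\|\nabla^{k+1}\ul\my\|\le\frac2w\|\nabla^k\ul\mmu\|$. Therefore
\[
\|\ul\my\|_{n+1}\le1+\frac{2s}w\|\ul\mmu\|_n=1+\frac{\|\ul\mmu\|_n}{3d},
\]
and likewise for $\ul\mx$ and $\ul\mv$. So the second pair of bounds for $n$ implies the first pair for $n+1$. All four norms equal one for $n=0$, and induction completes the proof.
\end{IEEEproof}

\begin{lemma}\label{lem:balance}
Every front for $\mc$ satisfies $|U(\mv_+;\mc)-U(\mv_-;\mc)|\le12L'(1)\,2^{-w/(18d)}$.
\end{lemma}
\begin{IEEEproof}
Let $n=\lfloor s/3\rfloor=\lfloor w/(18d)\rfloor$. It suffices to prove the bound $6L'(1)2^{-n}$. Since $-1\le U\le L'(1)$, we may assume $n\ge1$.

For each of the sequences $\ul\ma\in\{\ul\mv,\ul\mx,\ul\mmu,\ul\my\}$, form the Newton polynomials
\[
\ma_i(z)=\sum_{k=0}^n\binom zk(\nabla^k\ul\ma)_i,\qquad z\in\mathbb C .
\]
They have mass one, and $\ma_i(j)=\ma_{i+j}$ for $j=0,\dots,n$. Interpolation commutes with averaging, so $\ul\mx(z)=A^\top\ul\mv(z)$ and $\ul\my(z)=A\ul\mmu(z)$. If $|z|\le2n$ and $k\le n$, then $|\binom zk|\le s^k/k!$. Hence $\|\ma_i(z)\|\le\|\ul\ma\|_n$ on this disc.

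\emph{Residuals.} Let $\mr(z)$ be either $\mmu_i(z)-\rho^\cn(\mx_i(z))$ or $\mv_i(z)-\mc\vn\lambda^\vn(\my_i(z))$. Shifts of a front are fixed points, so $\mr$ vanishes at $0,1,\dots,n$. By Lemma~\ref{lem:smooth} and \eqref{eq:scale}, $\|\mr(z)\|\le6$ for $|z|\le2n$. Apply the maximum principle on this disc to the polynomial $M_k(\mr(z))/\prod_{j=0}^n(z-j)$. For $t\in[0,1]$ and every $k$, it gives
\begin{equation}\label{eq:resid}
|M_k(\mr(t))|\le6\prod_{j=0}^n\frac{|t-j|}{2n-j}\le6\cdot\frac{n!}4\cdot\frac{(n-1)!}{(2n)!}=\frac3{2n\binom{2n}n}\le3\cdot4^{-n}.
\end{equation}

\emph{Velocities.} Each of the four sequences is nondecreasing. By Proposition~\ref{prop:slope}, the sum $\sum_i|(\nabla\ul\ma)_i|_\Ent$ telescopes and is at most one. Therefore $\sum_i|(\nabla^k\ul\ma)_i|_\Ent\le2^{k-1}$ for $k\ge1$. On $[0,1]$, the derivative of $\binom tk$ is a sum of $k$ terms, each of modulus at most $(k-1)!/k!$. Thus
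\begin{equation}\label{eq:veloc}
\sum_i|\dot\ma_i(t)|_\Ent\le\sum_{k=1}^n2^{k-1}\le2^n,\qquad t\in[0,1].
\end{equation}

\emph{Change of potential.} Let $W_i(t)$ be the local potential of $\ul\mv(t),\ul\mmu(t)$. Lemma~\ref{lem:dW}, \eqref{eq:resid}, and \eqref{eq:veloc} give $|\sum_i\dot W_i(t)|\le6L'(1)2^{-n}$. On the other hand, $W_i(1)=W_{i+1}(0)$, and $W_i(0)\to U(\mv_\pm;\mc)$ as $i\to\pm\infty$. By Fubini's theorem,
\[
\int_0^1\sum_i\dot W_i(t)\,dt=\sum_i\big(W_{i+1}(0)-W_i(0)\big)=U(\mv_+;\mc)-U(\mv_-;\mc).
\]
The bound follows.
\end{IEEEproof}

The next theorem replaces the condition $w>K_{\lambda,\rho}/(2\Delta E)$ of \cite{KYMP12,KYMP14}.

\begin{theorem}\label{thm:sat}
Let $(\lambda,\rho)$ have degree scale $d$, and let $\mc$ be a BMS channel with $\Delta E(\mc)>0$. If
\[
w>18\,d\log_2\frac{12L'(1)}{\Delta E(\mc)},
\]
then, for every $N$, the only fixed point of coupled DE is the constant sequence $\Di$.
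\end{theorem}
\begin{IEEEproof}
Otherwise, take $\mc'$ and the front given by Lemma~\ref{lem:front}. Since $\mc'\preceq\mc$ and $U(\mv_-;\mc')=0$, Lemma~\ref{lem:balance} gives
\[
\Delta E(\mc)\le U(\mv_+;\mc)\le U(\mv_+;\mc')\le12L'(1)\,2^{-w/(18d)}.
\]
This contradicts the choice of $w$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:rs} gives $\hmap=\h^*$, and Lemma~\ref{lem:converse} gives $\h_w\le\h^*$. Suppose that $\h<\h^*$ and that some chain with channel $\mc(\h)$ fails to decode. By Lemma~\ref{lem:gap}, Theorem~\ref{thm:sat}, and \eqref{eq:derivs},
\[
2^{-14}d^{-10}(\h^*-\h)^5\le36\,d\,2^{-w/(18d)} .
\]
Since $36\cdot2^{14}<15^5$, part a) follows. Part b) is proved in Appendix~\ref{app:sharp}.
\end{IEEEproof}

Because the constants do not depend on the channel, the universality theorem of \cite{KRU13} can be made quantitative.

\begin{corollary}\label{cor:cap}
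Fix a rational $\beta\in(0,1)$. There is a constant $C_\beta$ with the following property. For every $\delta\in(0,1/2)$, some regular ensemble of design rate $1-\beta$ has degrees at most $C_\beta\log(1/\delta)$, and all its chains with $w\ge C_\beta\log^2(1/\delta)$ decode on every BMS channel of capacity at least $1-\beta+\delta$.
\end{corollary}
\begin{IEEEproof}
See Appendix~\ref{app:cap}.
\end{IEEEproof}

As usual, termination reduces the design rate of the chain by $O(w/N)$.

\section{Conclusions}

For every LDPC ensemble without degree-one nodes and every ordered family of BMS channels, the coupled BP threshold converges exponentially in $w$ to the MAP threshold of the underlying ensemble. The exponent has order $w/d$, and this order cannot be improved over the ensembles of degree scale $d$. The numerical constants have not been optimized.

The exponential rate comes from two features of DE: the node updates are polynomial, and each average over the window gains one finite difference at a cost of $2/w$. It remains open to determine the exact rate, or an exponential lower bound on the gap, for a fixed ensemble such as $(3,6)$.

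\appendices

\section{Proof of Theorem~\ref{thm:rs}}\label{app:rs}

As in \cite{CKPZ18,CHLMPP20}, the proof combines pinning \cite{Mon08}, interpolation \cite{Mon05}, and the Aizenman--Sims--Starr scheme \cite{ASS03}. Write $\rho(\alpha)=\sum_j\rho_j\alpha^{j-1}$, so that $\rho_j/j=R_j/R'(1)$. Only indices $j$ with $\rho_j>0$ are used. Let $D$ be the maximum node degree. Implied constants may depend on $(\lambda,\rho)$.

\subsection{A Diluted Model}

Let $X$ be uniform on $\{0,1\}^n$, and observe each bit through $\mc$. Each bit has a number of sockets equal to its degree. A \emph{factor} occupies some sockets and reveals the modulo-two sum of their bits through a BMS channel. A \emph{check} reveals this sum exactly, and a \emph{pin} is a check with one socket. A \emph{$\mb$-factor} has one socket and channel $\mb$.

Given the number of factors of each type, they are placed on distinct, uniformly random sockets. Let $\cO$ consist of the graph and all outputs. Adding a factor decreases $H(X\mid\cO)$ by an amount in $[0,1]$. With the degrees and checks of LDPC$(\lambda,\rho)$, we have $H(X\mid\cO)=\E\,H(X^n\mid Y^n)$, because channel symmetry gives all cosets of a code the same conditional entropy.

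Fix $\delta\in(0,1)$, an integer $\Theta\ge1$, and $\mb\in\cX$. Put $\mu_j=(1-\delta)L'(1)\rho_j/j$. The \emph{diluted model} at time $t\in[0,1]$ has the following independent ingredients:
\begin{itemize}
\item variable degrees drawn independently from $L$;
\item a Poisson number of degree-$j$ checks with mean $tn\mu_j$, for each $j$;
\item a Poisson number of $\mb$-factors with mean $(1-t)(1-\delta)nL'(1)$;
\item a number $\theta$ of pins, uniform on $\{0,\dots,\Theta-1\}$.
\end{itemize}
Except with probability exponentially small in $n$, at least $\delta n$ sockets remain free. If the factors do not fit, set the entropy to zero. Entropies are at most $n$, so these exceptional events are negligible in all that follows. Let $F_n(t)$ be the expected conditional entropy. We claim that
\begin{align}
F_n(1)/n&=\tfrac1n\E\,H(X^n\mid Y^n)+O(\delta)+o(1),\label{eq:end1}\\
F_n(0)/n&=\Ent(\mc\vn L^\vn(\mb))+O(\delta)+o(1).\label{eq:end0}
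\end{align}

For \eqref{eq:end0}, remove the pins and put a $\mb$-factor on every free socket. For \eqref{eq:end1}, first delete $O(\delta n)$ checks from LDPC$(\lambda,\rho)$, leaving $\lfloor n\mu_j\rfloor$ of each degree $j$. After relabeling, the diluted model differs from this one by $O(\sqrt n+\Theta)$ factors and $O(\sqrt n)$ sockets in expectation. Deleting a socket changes the expected entropy by at most one. Indeed, moving its edge, if it has one, to a uniform free socket produces a uniform placement on the remaining sockets and alters at most one factor.

\subsection{Entropy Increments}

Let $\varepsilon$ denote any quantity with $\lim_{\Theta\to\infty}\limsup_{n\to\infty}|\varepsilon|=0$, uniformly in $t$. To each free socket, associate the binary symmetric channel whose crossover probability is the posterior probability, given $\cO$, of the less likely value of its bit. Let $\mx\in\cX$ be the uniform mixture of these channels. It is a function of $\cO$.

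\begin{lemma}\label{lem:inc}
In the diluted model, perform one of the following operations on uniformly random free sockets. Up to an error $\varepsilon$, the expected change of the conditional entropy is:
\begin{enumerate}[a)]
\item $-\E\,\Ent(\mx^{\cn j})$, on adding a check of degree $j\le D$;
\item $\E\ip{\mx-\Di}\mb$, on adding a $\mb$-factor;
\item $\E\big[\Ent(\mc\vn\mx^{\cn(j_1-1)}\vn\cdots\vn\mx^{\cn(j_l-1)})-\sum_a\Ent(\mx^{\cn(j_a-1)})\big]$, on adding a new bit, its channel output, and $l\le D$ checks of degrees $j_1,\dots,j_l\le D$ that each contain it once.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Place all factors other than the pins, and list the remaining sockets in uniformly random order. Let $\cO'$ record the graph, the outputs so far, and this order. Let $Z_1,Z_2,\dots$ be the bits at the listed sockets. Use the first $\theta$ sockets for the pins and the next $J=D^2$ for the operation, and call the latter bits \emph{test bits}.

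By exchangeability, $a_i=H(Z_{i+1}\mid Z_1,\dots,Z_i,\cO')$ is nonincreasing in $i$, and it lies in $[0,1]$. Given $\theta$, the expected divergence between the joint posterior of the test bits and the product of its marginals is
\[
Ja_\theta-\sum_{i=0}^{J-1}a_{\theta+i}\le J(a_\theta-a_{\theta+J}).
\]
Its average over $\theta$ is at most $J^2/\Theta$.

The change in a) is minus the conditional entropy of the new parity. In b), it is minus the conditional mutual information between a test bit and the new output. In c), let $X_0$ be the new bit, $Y_0$ its output, and $S$ the vector of new parities. By the chain rule, the change is
\[
H(X_0\mid Y_0)-H(S\mid Y_0,\cO)=H(X_0\mid S,Y_0,\cO)-H(S\mid X_0,\cO),
\]
where the locations of the new edges are also conditioned on.

Each of these is the expectation of a fixed continuous function of the joint posterior of the test bits, which ranges over a compact simplex. By Pinsker's inequality, replacing the posterior by the product of its marginals costs $\varepsilon$. Sampling the test sockets with replacement costs a further $o(1)$.

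After these changes, a sum of $j$ test bits has mean conditional entropy $\Ent(\mx^{\cn j})$. In c), the new parities are independent observations of $X_0$ through the channels $\mx^{\cn(j_a-1)}$. This gives a) and c). In b), we obtain $\Ent(\mx\vn\mb)-\Ent(\mx)=\Ent(\mb)-\Ent(\mx\cn\mb)=\ip{\mx-\Di}\mb$.
\end{IEEEproof}

\subsection{Lower Bound}

Fix $\ma\in\cX$ and take $\mb=\rho^\cn(\ma)$. Differentiating the Poisson weights and using Lemma~\ref{lem:inc}a,b gives
\[
\frac{F_n'(t)}n=(1-\delta)L'(1)\,\E\sum_k\gamma_k\Big[\frac{R(M_k(\mx))-1}{R'(1)}+(1-M_k(\mx))\rho(M_k(\ma))\Big]+\varepsilon .
\]
The bracket is a convex function of $M_k(\mx)\in[0,1]$. Its minimum is attained at $M_k(\ma)$ and equals $-\varphi(M_k(\ma))$. Hence $F_n'(t)/n\ge-L'(1)\Phi(\ma)+\varepsilon$. Integrate over $t$ and apply \eqref{eq:end1} and \eqref{eq:end0}. Letting $n\to\infty$, then $\Theta\to\infty$, and then $\delta\to0$, we get
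\[
\liminf_n\tfrac1n\E\,H(X^n\mid Y^n)\ge-U(\ma;\mc).
\]

\subsection{Upper Bound}

Set $t=1$ and write $F_n=F_n(1)$. Let $f(\mathbf m)$ be the expected entropy of the model with $n$ bits, given its vector $\mathbf m=(m_j)$ of check counts. For $n+1$ bits, write the check counts as $\mathbf m+\mathbf p$, where the $m_j$ and $p_j$ are independent Poisson variables with means $n\mu_j$ and $\mu_j$.

Consider the last bit. With probability $1-o(1)$, it has no pin and meets no check twice. In that case, label each of its sockets either as free or by the degree of the check occupying it. Let $k_j$ be the number of labels $j$. Given the labels, deleting this bit and its checks leaves the model with $n$ bits and check counts $\mathbf m+\mathbf p-\mathbf k$. Restoring them is the operation in Lemma~\ref{lem:inc}c.

Now condition on $\mathbf m$, $\mathbf p$, $\theta$, and the first $n$ degrees. By the law of large numbers, the conditional law of the last degree and its labels is within expected total variation $o(1)$ of the following law. The degree is drawn from $L$. Each socket is then, independently, free with probability $\delta$ and labeled $j$ with probability $(1-\delta)\rho_j$.

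Deleting the last bit and its factors always changes the entropy by $O(1)$, and leaves a uniform placement with $O(1)$ fewer factors. So, whatever is attached to the last bit, the conditional expected entropy is within $O(1)$ of that of the model with $n$ bits and counts $\mathbf m+\mathbf p$. We may therefore replace the law of the labels by the independent law above at a cost $o(1)$. This yields
\[
F_{n+1}-F_n=\E\big[f(\mathbf m+\mathbf p-\mathbf k)-f(\mathbf m)\big]+\E\,g(\mathbf m+\mathbf p-\mathbf k)+o(1).
\]
Here $g$ is the expected change caused by operation c) for the given labels, and $\mathbf m$, $\mathbf p$, and the labels are independent.

Shifting $\mathbf m$ by a fixed vector $\mathbf q$ changes its law by $O(\|\mathbf q\|_1/\sqrt n)$ in total variation, where the constant may depend on $\delta$. The function $g$ and the one-step increments of $f$ are bounded. Thus, after writing the first difference as a sum of one-step increments, all of these may be evaluated at $\mathbf m$ at a cost $o(1)$.

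Since $\E k_j=(1-\delta)L'(1)\rho_j$, Lemma~\ref{lem:inc}a,c now gives, with $\my=\delta\Dz+(1-\delta)\rho^\cn(\mx)$,
\begin{align*}
F_{n+1}-F_n&=\E\Big[\sum_j(\E k_j-\mu_j)\Ent(\mx^{\cn j})+\Ent(\mc\vn L^\vn(\my))-(1-\delta)L'(1)\Ent(\rho^\cn(\mx))\Big]+\varepsilon\\
&=\E\big[\Ent(\mc\vn L^\vn(\my))-(1-\delta)L'(1)\Phi(\mx)\big]+\varepsilon\\
&\le-\min_\cX U(\cdot;\mc)+O(\delta)+\varepsilon .
\end{align*}
Sum over $n$, apply \eqref{eq:end1}, and take limits in the same order as before. This proves the matching upper bound.\hfill\IEEEQED

\section{Proof of Theorem~\ref{thm:main}b}\label{app:sharp}

A fixed point evaluates $\lambda$ only on a discrete set, whereas the potential involves the integral of $\lambda$. We lower $\lambda$ in a gap of that set, in the manner of classical arguments on the spacing of quadrature nodes. This raises the MAP threshold without helping the decoder. The constants $C_1,C_2,C_3,K$ below are absolute.

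\subsection{A Class of Ensembles}

Let $k=\lfloor d/12\rfloor$. Call a polynomial $\ell(z)=\sum_{j\ge2}\ell_jz^j$ \emph{admissible} if $\ell(1)=1$, $\ell_2\ge1/2$, and $0\le\ell_j\le2^{1-j}$ for $j\ge3$. Set
\[
\lambda(\alpha)=\ell(\alpha^k),\qquad\rho(\alpha)=\alpha^{12k}.
\]
This pair has degree scale $d$, because $(1+1/d)^k<1.1$ and $\ell(1.1)<2$. Also, $z^2/2\le\ell(z)\le z^2$ on $[0,1]$.

On the BEC, identify the measure $x\Dz+(1-x)\Di$ with its erasure probability $x$. Then \eqref{eq:de} becomes $u_i=g(x_i)$ and $v_i\mapsto\h_i\lambda(y_i)$, where $g(x)=1-(1-x)^{12k}$. By \eqref{eq:phi}, with $y=g(x)$,
\[
U(x;\h)=L'(1)\big[\Psi(y)-\h\Lambda(y)\big],\qquad\Psi(y)=\int_0^yg^{-1},\qquad\Lambda(y)=\int_0^y\lambda .
\]
We have $\Psi(y)\ge y^2/(24k)$ and $\Lambda(y)\le y^{2k+1}/(2k+1)$. Also, $\Psi(1)=1/(12k+1)$ and $\Lambda(1)\ge1/(4k+2)$. Hence
\begin{equation}\label{eq:ratio}
\frac{\Psi(y)}{\Lambda(y)}\ge\frac1{12y^k},\qquad\h^*=\inf_{0<y\le1}\frac{\Psi(y)}{\Lambda(y)}\in\Big[\frac1{12},\frac12\Big].
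\end{equation}

To justify the formula for $\h^*$, note that Lemma~\ref{lem:gap} gives $\h^*\le\inf\Psi/\Lambda$. Below this infimum, $U(x;\h)>0$ for all $x\in(0,1]$, and all small $x$ lie in the basin because $\lambda'(0)=0$. The energy gap over erasure measures is therefore positive. On the BEC, the proof of Theorem~\ref{thm:sat} uses only erasure measures, so all chains decode for large $w$, as in \cite{YJNP12}. Lemma~\ref{lem:converse} gives the reverse inequality.

\subsection{A Gap in the Fixed Point}

Let $\ell$ be admissible and $\h\in[1/12,1]$. Let $(v_i)$ be the maximal fixed point for the profile equal to $\h$ on $i\ge1$ and to $0$ elsewhere. It is nondecreasing. Put $z_i=y_i^k$.

Suppose that some $i\ge1$ has $z_i\in[\frac1{24},\frac1{12}]$. Let $i_1$ be the first such index, and let $i_1+q$ be any such index. All $i\ge i_1$ satisfy $v_i\ge\kappa:=24^{-3}$. So $x_{i_1+j}\ge\kappa\min\{1,(j+1)/w\}$ for $j\ge0$. Bernoulli's inequality and \eqref{eq:de} now give
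\[
\frac{11}{12k}\le1-y_{i_1+q}=\frac1w\sum_{j=0}^{w-1}(1-x_{i_1+q+j})^{12k}\le e^{-12\kappa k}+\frac{e^{-12\kappa kq/w}}{12\kappa k}.
\]
For large $d$, we have $e^{-12\kappa k}\le5/(12k)$, and therefore $q\le C_1w/k$.

Since $w\ge k$, the following holds with $r=k/(C_2w)$, whatever the choice of $\ell$ and $\h$. Some interval $(z_0-r,z_0+r)\subset[\frac1{24},\frac1{12}]$ contains no $z_i$ with $i\ge1$.

\subsection{The Perturbation}

Let $m$ be the least odd integer with $m\ge K/r$, where $K\ge2$ is chosen below. Let $P_m$ be the Chebyshev polynomial of degree $m$, so that $|P_m(t)|=|\sin(m\arcsin t)|$ on $[-1,1]$. The Jackson-type kernel $Q(t)=(P_m(t)/t)^4$ is a polynomial. It satisfies
\[
0\le Q(t)\le\min\{m^4,t^{-4}\}\ \text{ for }|t|\le1,\qquad Q(t)\ge(2m/\pi)^4\ \text{ for }|t|\le1/m .
\]
For an interval $(z_0-r,z_0+r)\subset[\frac1{24},\frac1{12}]$, define
\[
p(z)=z^2(1-z)\big((z-z_0)^2-r^2\big)Q(z-z_0).
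\]
This polynomial has degree $4m+1$ and is nonnegative on $[0,1]$ outside the interval. The absolute values of its coefficients sum to at most $C_3^m$, with $C_3\ge1$, because those of $P_m$ sum to at most $3^m$.

If $y^k\ge1/12$, then
\begin{equation}\label{eq:neg}
\int_0^yp(\alpha^k)\,d\alpha=\frac1k\int_0^{y^k}z^{1+1/k}(1-z)\big((z-z_0)^2-r^2\big)Q(z-z_0)\,dz\le-\frac1k .
\end{equation}
Indeed, the positive part of the second integral is at most $\int_{-1}^1t^2Q(t)\,dt\le3m$. The range $|z-z_0|\le1/m$ contributes at most $-cr^2m^3\le-cK^2m$, for an absolute constant $c>0$. So \eqref{eq:neg} holds once $K$ is large enough.

We now make the choices in order. The numbers $r$, $m$, and $\delta=2^{-4m-1}C_3^{-m}$ depend only on $w$ and $k$. Let $\ell$ be the admissible polynomial of degree $4m+1$ with $\ell_j=2^{-j}$ for $3\le j\le4m+1$; it has $\ell_2\ge3/4$. Let $\h^*$ be its threshold, and put $\h=\h^*+\delta/48$. Take the fixed point $(v_i)$ above, an interval free of its values $z_i$, and the corresponding $p$. By Lemma~\ref{lem:converse} and monotonicity, $v_+=\lim_iv_i>0$. Finally, set
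\[
\tilde\ell=\ell+\delta p .
\]
This polynomial is admissible, since $p(1)=0$ and $\delta|p_j|\le2^{-j}$. Tildes denote quantities for $\tilde\ell$.

\emph{The MAP threshold increases.} If $y^k\ge1/12$, then \eqref{eq:neg} and $\Lambda\le1/k$ give $\tilde\Lambda(y)\le(1-\delta)\Lambda(y)$. If $y^k<1/12$, then $\Psi(y)/\tilde\Lambda(y)\ge1$ by \eqref{eq:ratio}. Hence $\tilde\h^*\ge(1+\delta)\h^*\ge\h^*+\delta/12$.

\emph{Decoding still fails.} By construction, $v_i=\h\ell(z_i)\le\h\tilde\ell(z_i)$ for all $i\ge1$. Let $\tilde\mT$ be the DE map of the perturbed chain of length $2N$, with erasure probability $\h'=\h^*+\delta/24>\h$. Put $v_i'=\min\{v_i,v_{2N+1-i}\}$.

For $1\le i\le N-w+1$, we have $\tilde\mT(\ul v')_i=\h'\tilde\ell(z_i)\ge v_i'$. For the remaining $w-1$ indices $i\le N$, all arguments of $\tilde\mT(\ul v')_i$ tend to $v_+$ as $N\to\infty$. So $\tilde\mT(\ul v')_i$ tends to a limit of at least $(\h'/\h)v_+>v_+\ge v_i'$. The map $\tilde\mT$ commutes with reflection of the chain. Thus $0\ne\ul v'\le\tilde\mT(\ul v')$ for large $N$, and $\tilde\h_w\le\h'$.

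The perturbed ensemble therefore has gap at least $\delta/24$. Since $m=O(w/d)$ and $w\ge d$, this is at least $e^{-Cw/d}$.\hfill\IEEEQED

\section{Proof of Corollary~\ref{cor:cap}}\label{app:cap}

Consider the $(l,r)$-regular ensemble with $l/r=\beta$ and $l\ge8$. Let $\Ent(\mc)\ge\beta/2$, and suppose that a minimizer $\mx$ has $U(\mx;\mc)<0$. Put $m=M_1(\mx)$, $\my=\rho^\cn(\mx)$, and $q=M_1(\my)=m^{r-1}$. Since $\varphi$ is decreasing, \eqref{eq:phi} and \eqref{eq:compare} give
\begin{equation}\label{eq:cap}
l\varphi(m)<\Ent(\mc\vn\my^{\vn l})\le\min\{\Ent(\mc),(1-q)^{l/2}\}.
\end{equation}
Using $1-s\ge(1-\rho(s))/(r-1)$ in \eqref{eq:phi}, we get $l\varphi(m)\ge\beta(1-q)^2/2$. As $l/2-2\ge l/4$, it follows that $(1-q)^l\ge(\beta/2)^4$. By Lemma~\ref{lem:single}a and \eqref{eq:compare},
\[
\sqrt{1-m}\ge\Bh(\mx)\ge\Bh(\mc)\Bh(\my)^{l-1}\ge\Ent(\mc)(1-q)^l\ge(\beta/2)^5 .
\]
So $m\le1-\kappa$ with $\kappa=(\beta/2)^{10}$, and \eqref{eq:cap} yields
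\[
\Ent(\mc)>l\varphi(m)=\beta(1-m^r)-l(1-m)m^{r-1}\ge\beta-(l+1)e^{-\kappa(r-1)} .
\]
Thus every family has $\h^*\ge\beta-(l+1)e^{-\kappa(r-1)}$, provided that the right side is at least $\beta/2$.

Choose $r=O(\log(1/\delta))$ so that this gives $\h^*\ge\beta-\delta/2$. Theorem~\ref{thm:main}a with $d=r$ then gives $\h_w>\beta-\delta$ for $w\ge C_\beta\log^2(1/\delta)$. Every BMS channel belongs to a family, namely its mixtures with $\Di$ and with $\Dz$, and its capacity is $1-\Ent(\mc)$.\hfill\IEEEQED

\end{document}
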